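\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}

\title{Closed geodesics and the volume of their complements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the complement of a typical closed orbit of the geodesic flow on a hyperbolic surface of finite area has volume comparable to the length of the orbit. The same holds for the modular link defined by the class group of a real quadratic field, unless the $L$-function of the field has a Siegel zero. Both results follow from a lower bound for the volume which is valid for every well spread link of closed orbits.
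\end{abstract}
\maketitle

\section{Introduction}

This paper is motivated by a numerical observation of Brandts, Pinsky and Silberman \cite{BrPS}. The ideal classes of a real quadratic field define a link of closed orbits of the geodesic flow on the modular surface. This flow lives on the complement of a trefoil, and removing the link as well leaves a hyperbolic manifold \cite{FH}. In their computations its volume grows linearly with the total length of the link.

Let $\Lambda<\PSL_2(\R)$ be a lattice and let $X=\Lambda\backslash\PSL_2(\R)$, with Haar probability measure $\mu$ and a left invariant metric. The geodesic flow is $g\mapsto ga_t$, where $a_t=\mathrm{diag}(e^{t/2},e^{-t/2})$.

\begin{definition}
A \emph{link} is a finite union $\Gamma\subset X$ of closed orbits, and $\ell(\Gamma)$ is its length. Let $W$ be its compact exterior, with the cusps of $X$ truncated. We put $\Vol(\Gamma)=v_3\|W,\partial W\|$, where $\|\cdot\|$ is the simplicial volume and $v_3$ is the volume of the regular ideal tetrahedron. When $X\setminus\Gamma$ is hyperbolic, this is its hyperbolic volume.
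\end{definition}

Bergeron, Pinsky and Silberman \cite{BPS} proved that
\begin{equation}\label{eq:upper}
\Vol(\Gamma)\le C_\Lambda\,\ell(\Gamma).
\end{equation}
No reverse inequality holds for all links, since arbitrarily long geodesics can have bounded volume. Rodr\'iguez-Migueles \cite{RM} bounded the volume from below by counting homotopy classes of arcs in pairs of pants. From his bound, Cremaschi, Krifka, Mart\'inez-Granado and Vargas Pallete \cite{CKMV} obtained a lower bound of order $\ell/\log\ell$ for generic geodesics. To our knowledge this is the best earlier result, and it left open whether \eqref{eq:upper} gives the true order for typical geodesics or for class groups. For recent work relating volume to the braid index of Lorenz links, see \cite{dPHR}.

Bonatti and Pinsky \cite{BP} identify the modular flow, with its cusp opened, with a geometric Lorenz flow. To do so they match a transverse rectangle and its two foliations in the two flows, and observe that the rest of the manifold contributes nothing. We make a similar comparison for many microscopic rectangles at once. Each is matched with a rectangle in the suspension of one fixed pseudo-Anosov map. The following theorem \cite{Th,CT} is what allows us to discard everything outside the rectangle.

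\begin{theorem*}[Thurston, Cannon--Thurston]
The mapping torus of a pseudo-Anosov map of a closed surface is hyperbolic. The inclusion of the universal cover of the fibre into $\mathbb H^3$ extends continuously to the circle at infinity.
\end{theorem*}

Our main result is a lower bound for an individual link.

\begin{theorem}\label{thm:main}
For every compact $\Omega\subset X$ and every $\alpha>0$ there are $c,r_0>0$ with the following property. If $r<r_0$, and the points of $\Omega$ within distance $r$ of a link $\Gamma$ have measure at least $\alpha$, then $\Vol(\Gamma)\ge c\,r^{-2}$.
\end{theorem}

The two applications determine the order of growth of the volume.

\begin{theorem}\label{thm:typical}
\begin{enumerate}
\item For every $\Lambda$ there is $c>0$ such that, among the closed orbits $\gamma$ of length at most $T$, the proportion satisfying $c\,\ell(\gamma)\le\Vol(\gamma)\le C_\Lambda\ell(\gamma)$ tends to $1$ as $T\to\infty$.
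\item There are $c,C>0$ such that the modular knot $\gamma$ coded by a uniformly random word of length $n$ in $L,R$ satisfies $cn\le\Vol(\gamma)\le Cn$ with probability tending to $1$.
\end{enumerate}
\end{theorem}

By \cite{Gh,BP}, the second statement also describes the periodic orbits of the geometric Lorenz flow of \cite{BP} in the complement of its invariant trefoil. The first also holds in the projective tangent bundle used in \cite{CKMV}. Indeed, the complement there is doubly covered by the complement of both orientations of $\gamma$, and the hypothesis of Theorem~\ref{thm:main} survives adding components.

For a fundamental discriminant $D>0$, let $\chi_D$ be its quadratic character and $\Gamma_D$ the link of all closed orbits of discriminant $D$. By the class number formula, $\ell(\Gamma_D)=2\sqrt D\,L(1,\chi_D)$.

\begin{theorem}\label{thm:arith}
For every $\kappa>0$ there is $c>0$ such that
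\[
c\,\ell(\Gamma_D)\le\Vol(\Gamma_D)\le C\,\ell(\Gamma_D)
\]
for all large $D$ such that $L(s,\chi_D)$ has no zero in $[1-\kappa/\log D,1]$.
\end{theorem}

Under the generalized Riemann hypothesis this covers all large $D$. Unconditionally, for a suitable $\kappa$, the theorem of Landau and Page leaves only $O(\log\log Y)$ exceptions up to $Y$ \cite[Chapter 11]{MV}.

Section~\ref{sec:model} describes the model flow. In Section~\ref{sec:patches} we use it to build a bounded cocycle on the link complement, and prove Theorem~\ref{thm:main}. The last two sections contain the applications.

One may further ask whether the ratio $\Vol/\ell$ converges, as the data of \cite{BrPS} suggest. We prove that it stays between two positive constants; its convergence remains open.

\section{The hyperbolic model}\label{sec:model}

We regard $\mathbb H^3$ as the unit ball of $\R^3$, and write $B(\rho)$ for the open Euclidean ball of radius $\rho$ about $0$. Fix $\delta=10^{-3}$. A subset of the unit ball is \emph{small} if it has Euclidean diameter at most $\delta$ and misses $B(1/2)$. It is \emph{tiny} if it has diameter at most $\delta/3$ and misses $B(3/4)$. A tiny set, together with any collection of tiny sets meeting it, is small.

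Let $P\subset\R^2\setminus\{0\}$ be the image of $\Z^2$ under a rigid motion taking the eigendirections of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ to the horizontal and vertical directions. The distances between points of $P$ in the metric $e^{2t}dx^2+e^{-2t}dy^2$ are bounded below, uniformly in $t$. In particular, no two points of $P$ share a coordinate.

Let $E$ be the universal orbifold cover of the plane with a cone point of order two at each point of $P$. With the lifted flat metric, $E$ is a $\mathrm{CAT}(0)$ plane with cone angles $4\pi$. It is the universal cover of a closed surface of genus at least two, to which the matrix lifts as a pseudo-Anosov map. The universal cover of the mapping torus is $E\times\R$, with the metric
\[
e^{2t}dx^2+e^{-2t}dy^2+dt^2 .
\]
The hyperbolic structure therefore gives a homeomorphism $\Psi:E\times\R\to\mathbb H^3$ which is a uniformly continuous quasi-isometry. Choose a point of $E$ over the origin, call it $o$, identify it with $(o,0)$, and normalize $\Psi(o)=0$. Let $E_R$ be the component containing $o$ of the preimage of $[-R,R]^2$.

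\begin{lemma}\label{lem:model}
There are $R$ and $D_0$ such that the boundary of $[-R,R]^2$ misses $P$ and, with $\tau=2\log R$, the following hold.
\begin{enumerate}
\item $\Psi^{-1}(B(1/2))$ lies in the interior of $E_R\times[-\tau,\tau]$.
\item For every component $b$ of $\partial E_R$, the set $\Psi(b\times[-\tau,\tau])$ is tiny.
\item If a connected set $Z\subset E_R$ lies over a vertical strip of width $R^{-3}$, then $\Psi(Z\times\{\tau\})$ is tiny. The same holds for horizontal strips, with $-\tau$ in place of $\tau$.
\item If $d(o,w')\ge D_0$, then the set of $w\in E\times\R$ with Gromov product $(w|w')_o\ge D_0/2$ has tiny image under $\Psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement holds for large $R$. A geodesic of $E\times\R$ far from $o$ is sent to a uniform quasi-geodesic far from $0$, which has small Euclidean diameter. This gives (4) for large $D_0$.

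In (3), the set $Z\times\{\tau\}$ lies over a rectangle whose sides have length at most $2/R$ at time $\tau$. For large $R$ this rectangle contains at most one point of $P$. So $Z\times\{\tau\}$ has diameter at most $1$, while its distance from $o$ is at least $\tau$.

For (2), consider the convex hull of $P\cap[-R,R]^2$. The annulus between it and the boundary of the square has bounded width and no cone points in its interior. Hence $b$ lies within bounded distance of a lift $b'$ of the boundary of the hull. All angles along $b'$ are at least $\pi$ on both sides, so $b'$ is a geodesic of $E$. Its distance from $o$ is at least $R-O(1)$. Since $E$ is Gromov hyperbolic, the diameter of $b$ in $E\cup\partial E$ tends to $0$ as $R\to\infty$, uniformly in $b$. By the Cannon--Thurston theorem, so does the diameter of $\Psi(b\times\{0\})$. Finally, the lines $\{z\}\times\R$ with $z\in b$ are geodesics. They are far from $o$, because a path of length $l$ from $o$ projects to a path of length at most $le^l$ in $E$. Their images therefore also have diameter tending to $0$.
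\end{proof}

We fix these constants from now on, and call a strip of width $R^{-3}$ \emph{thin}.

\subsection{Combining many copies of the model}

Each rectangle that we match with the model will give maps to the unit ball. We need to know that a simplex is seen by only boundedly many of them.

Let $Y$ be a set and let $\pi_i$, $i\in I$, be countably many maps from $Y$ to the unit ball, each taking the value $0$. We call $i$ and $j$ \emph{separated} if $Y=Y_i\cup Y_j$ with $\pi_i(Y_i)$ and $\pi_j(Y_j)$ small. This is a form of Behrstock's inequality \cite{Be}. The next lemma is a variant of the modification of projections due to Bestvina, Bromberg, Fujiwara and Sisto \cite{BBFS}. Projections were used to construct bounded classes in higher degree in \cite{FPS}.

\begin{lemma}\label{lem:views}
Suppose that any two indices are separated. There are maps $\pi_i':Y\to\R^3$, determined canonically by the family $(\pi_i)$, with $|\pi'_i-\pi_i|\le4\delta$ and the following property. For any $p_0,\dots,p_3\in Y$, there are at most four indices $i$ for which the points $\pi'_i(p_0),\dots,\pi_i'(p_3)$ are distinct and their convex hull meets $B(1/8)$.
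\end{lemma}

\begin{proof}
We have $\pi_j^{-1}(0)\subset Y_i$. Define $\pi_i(j)$ to be the circumcentre of $\pi_i(\pi_j^{-1}(0))$. It lies within $\delta$ of every point of $\pi_i(Y_i)$, so $|\pi_i(j)|\ge1/2-\delta$. Write $d_i(p,q)=|\pi_i(p)-\pi_i(q)|$ and $\theta=2\delta$. For $p\in Y$ and for $p\in I\setminus\{i,j\}$ we have
\begin{equation}\label{eq:B}
d_i(p,j)\le\theta\quad\text{or}\quad d_j(p,i)\le\theta .
\end{equation}
For $p\in Y$ this holds even with $\delta$. For an index $p$, apply that case to a point of $\pi_p^{-1}(0)$.

Fix an index $k$. For $i\ne k$ define the \emph{shadow} $S_i$ and the set $S_i^+$ by
\[
S_i=\{p\in Y: d_i(p,k)>6\theta\}\subset S_i^+=\{p\in Y:d_i(p,k)>4\theta\}.
\]
For distinct $i,j\neq k$, write $i\prec j$ if $d_i(j,k)>3\theta$.

\emph{The relation $\prec$ has no cycles.} Let $i_1\prec\dots\prec i_n$ be distinct. We show by downward induction that $d_{i_m}(i_n,k)>2\theta$ for $m<n$. This is clear for $m=n-1$. For smaller $m$, \eqref{eq:B} gives $d_{i_{m+1}}(k,i_m)\le\theta$, and so $d_{i_{m+1}}(i_n,i_m)>\theta$. Applying \eqref{eq:B} again gives $d_{i_m}(i_n,i_{m+1})\le\theta$, and the claim follows. For $m=1$, the claim and \eqref{eq:B} give $d_{i_n}(k,i_1)\le\theta$. Hence $i_n\not\prec i_1$.

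\emph{A finite family of shadows with connected intersection graph has its union in $S_i^+$ for one of its members $i$.} We argue by induction on the size of the family. Choose $i$ such that no member $j$ satisfies $j\prec i$. If $j\neq i$ is a member and $p\in S_j^+$, then $d_j(p,i)>\theta$, so $d_i(p,j)\le\theta$. Thus $\pi_i(S_j^+)$ has diameter at most $2\theta$. After removing $S_i$, each connected subfamily that remains meets $S_i$, and lies in some $S_j^+$ by induction. So it lies in $S_i^+$.

Call the union of a maximal connected family of shadows a \emph{cluster}. By \eqref{eq:B}, $\pi_k(S_i^+)$ has diameter at most $2\theta$. Hence so does the image under $\pi_k$ of any cluster. Define $\pi'_k$ on a cluster to be the circumcentre of this image, and put $\pi_k'=\pi_k$ elsewhere.

Now suppose that two indices $i,k$ have the property in the statement. Since $\pi_k'$ is constant on $S_i$, at most one of the four points has $d_i(p_m,k)>6\theta$. Since the hull at $i$ meets $B(1/8)$, one of them has $d_i(p_m,k)>1/3$. So three of the points $\pi_i(p_m)$ are close together and the fourth is far from them. Its label $m(i)$ does not depend on $k$. By symmetry $d_k(p_{m(k)},i)>1/3$, so \eqref{eq:B} gives $m(i)\ne m(k)$. There are only four labels.
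\end{proof}

\section{Rectangles in the geodesic flow}\label{sec:patches}

Let $\tilde X$ be the universal cover of $X$, and $\cO$ the space of orbits in $\tilde X$. It is an open strip, whose coordinates are lifts of the forward and backward endpoints of a geodesic, and $\tilde X\cong\cO\times\R$. A \emph{rectangle} in $\cO$ is a product of compact intervals.

\begin{definition}
A \emph{patch} for a link $\Gamma$ is a compact transverse disc $Q\subset X$, whose lifts project homeomorphically onto rectangles of $\cO$, together with a homeomorphism $h:Q\to[-R,R]^2$. We require that
\begin{itemize}
\item the first coordinate of $h$ depends only on the forward endpoint, and the second only on the backward endpoint;
\item $\partial Q\cap\Gamma=\emptyset$ and $h^{-1}(P)\subset\Gamma$.
\end{itemize}
A family of disjoint patches is \emph{independent} if, for any two distinct lifts of patches to $\tilde X$, the orbits meeting both cross the earlier lift within a thin vertical strip and the later lift within a thin horizontal strip. The strips are measured using the maps $h$.
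\end{definition}

The link may cross a patch in any number of further points.

\begin{theorem}\label{thm:patches}
There is an absolute constant $c_0>0$ such that $\Vol(\Gamma)\ge c_0N$ whenever $\Gamma$ has an independent family of $N$ patches.
\end{theorem}

We first construct the maps to which Lemma~\ref{lem:views} will be applied. The lifts of $\Gamma$ form a closed discrete set of \emph{punctures} in $\cO$. Let $\hat\cO$ be the universal cover of the punctured strip, completed by adding a point for each lift of a punctured neighbourhood of a puncture. Then $\hat X=\hat\cO\times\R$ is the cover of $X$ branched along $\Gamma$ with group $G=\pi_1(X\setminus\Gamma)$.

Let $\hat Q$ be a component of the preimage of a patch in $\hat X$. We identify it with its projection to $\hat\cO$, and write $\hat Q\times\R$ for the union of the orbits through it, with time $t$ measured from $\hat Q$. The boundary of $\hat Q$ consists of lines, each of which separates $\hat\cO$. Every point outside $\hat Q$ lies \emph{behind} exactly one of them.

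We will use the following fact. If two rectangles have no punctures on their boundaries, then a component of the preimage of one meets a component of the preimage of the other in a connected or empty set. Indeed, after removing the punctures, the union of the two rectangles is $\pi_1$-injective in the punctured strip. So the components over it are the vertices of copies of the Bass--Serre tree of the van Kampen amalgam, and two vertices of a tree share at most one edge.

Since $h^{-1}(P)\subset\Gamma$, the map $h$ lifts to maps $\hat h:\hat Q\to E_R$. A \emph{view} is a pair $i=(\hat Q,\hat h)$. The group $G$ acts on the views. If $G_i$ is the stabilizer of $i$, then $\hat h$ identifies $\hat Q/G_i$ with $E_R$.

Choose $t_0>0$ so that the flow boxes of time $[-t_0,t_0]$ over the patches are embedded and disjoint. Choose a point $w_b$ on each component $b$ of $\partial E_R$. Define $\pi_i$ on $\hat X$ by
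\[
\pi_i(z,t)=\Psi\bigl(\hat h(z),\ \tau\max(-1,\min(1,t/t_0))\bigr)\qquad\text{for }z\in\hat Q,
\]
and by $\pi_i=\Psi(w_b,0)$ on the orbits behind a boundary line that $\hat h$ maps to $b$. Then $\pi_{gi}\circ g=\pi_i$ for $g\in G$. By Lemma~\ref{lem:model}(1,2),
\begin{equation}\label{eq:homeo}
\pi_i \text{ induces a homeomorphism }\ \pi_i^{-1}(B(1/2))/G_i\to B(1/2).
\end{equation}

Two distinct views \emph{conflict} if they have the same $\hat Q$, and their maps $\hat h$ differ by a deck transformation of $E\to\R^2$ moving $o$ by less than $D_0$ in $E\times\R$. Each view conflicts with at most $K$ others, for an absolute constant $K$.

\begin{lemma}\label{lem:geometry}
\begin{enumerate}
\item Distinct views which do not conflict are separated.
\item Every point of $X$ has a neighbourhood $U$ such that $\pi_i(\hat U)$ has diameter at most $\delta$, for every view $i$ and every component $\hat U$ of the preimage of $U$.
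\item If $H$ is a deep enough cusp neighbourhood, then $\pi_i(\hat H)$ is small for every view $i$ and every component $\hat H$ of the preimage of $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $i=(\hat Q,\hat h)$ and $j=(\hat Q',\hat h')$.

Suppose first that $\hat Q=\hat Q'$, so that $\hat h'=g\hat h$ with $d(o,go)\ge D_0$. For every $w\in E\times\R$,
\[
(w|g^{-1}o)_o+(gw|go)_o=d(o,go)\ge D_0 .
\]
By Lemma~\ref{lem:model}(4), $\hat Q\times\R$ is the union of a set with tiny image under $\pi_i$ and a set with tiny image under $\pi_j$. Assign the orbits behind each boundary line to a set that contains a point over that line. The two images remain small by Lemma~\ref{lem:model}(2).

Suppose next that $\hat Q$ and $\hat Q'$ have disjoint projections to $\hat\cO$. Each lies behind one boundary line of the other, and every orbit lies behind at least one of these two lines. So the views are separated.

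In the remaining case the projections meet in a connected set $Z$. Say that its orbits cross $\hat Q$ first. Let $Y_i$ consist of the points over $Z$ at time at least $t_0$ after $\hat Q$, and of the orbits behind those boundary lines of $\hat Q$ which meet $Z$. Define $Y_j$ likewise, using times at least $t_0$ before $\hat Q'$. Independence and Lemma~\ref{lem:model}(2,3) show that $\pi_i(Y_i)$ and $\pi_j(Y_j)$ are small.

The two sets cover $Z\times\R$, because the flow boxes are disjoint. A point of $\hat Q'\setminus\hat Q$ can be joined to $Z$ within $\hat Q'$, so it lies behind a boundary line of $\hat Q$ meeting $Z$. The same holds with the roles exchanged. For a point outside both, follow a path until it first meets $\hat Q\cup\hat Q'$ and apply these cases. Thus $Y_i\cup Y_j=\hat X$.

(2) Let $U$ be a flow box of very small diameter $\rho$ over a rectangle with no punctures on its boundary. The set $U'=\hat U\cap(\hat Q\times\R)$ is connected or empty. If it is empty, then $\pi_i$ is constant on $\hat U$. Otherwise every point of $\hat U\setminus U'$ lies behind a boundary line that $U'$ meets. By Lemma~\ref{lem:model}(2), it suffices to show that $\pi_i(U')$ has diameter at most $\delta/3$.

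If $U'$ contains a point with $|t|\le t_0$, this follows from uniform continuity. If not, we may assume $t>t_0$ on $U'$. The forward endpoints of the orbits of $U'$ then span an arc of size $O(\rho)$ as seen from the patch, because that arc only shrinks when the observer moves backwards along one of these orbits. So $U'$ lies over a thin vertical strip, and Lemma~\ref{lem:model}(3) applies. These estimates are uniform in $i$ and $\hat U$, since there are finitely many patches.

(3) Take $H$ disjoint from $\Gamma$ and from the flow boxes. Its lifts to $\tilde X$ are simply connected and lift homeomorphically to $\hat X$. Put the cusp at $\infty$ in the upper half plane. The geodesics of a rectangle which enter the horoball are those whose endpoints satisfy $|\xi_+-\xi_-|\ge\mathrm{const}$. Moving the endpoints apart shows that this subset of the rectangle is connected. So $\hat H\cap(\hat Q\times\R)$ is connected or empty, and we may assume $t>t_0$ on it. A deep horoball has arbitrarily small visual size from the patch, so this set lies over a thin vertical strip. We conclude as in (2).
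\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:patches}]
Let $V\subset X$ be obtained by removing cusp neighbourhoods as in Lemma~\ref{lem:geometry}(3). Triangulate $V$ with $\Gamma$ as a full subcomplex, so finely that every $\pi_i$ varies by at most $\delta$ on each simplex of the preimage $\hat V\subset\hat X$.

\emph{The cocycle.} Fix a smooth probability density supported in $B(1/8)$. For $w_0,\dots,w_3\in\R^3$ let $J(w_0,\dots,w_3)$ be its integral over the oriented affine simplex with these vertices. Then $J$ is an alternating cocycle and $|J|\le1$.

Give the views independent uniform labels in $[0,1]$. \emph{Keep} a view if its label is smaller than those of all views conflicting with it. Each view is kept with probability at least $1/(K+1)$, and the kept views are pairwise separated. Apply Lemma~\ref{lem:views} to them. The resulting values $\pi_i'(p)$ are measurable functions of the labels, as they are limits of circumcentres of finite unions of shadow images. Put
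\[
\omega_i(p_0,\dots,p_3)=\pm\,\mathbb E\bigl[\mathbf 1_{i\text{ kept}}\,J(\pi'_ip_0,\dots,\pi_i'p_3)\bigr],\qquad \omega=\sum_i\omega_i,
\]
where the sign is the orientation sign of \eqref{eq:homeo}. The law of the labels is $G$-invariant. So $\omega$ is a $G$-invariant alternating cocycle on quadruples of points of $\hat X$, and $|\omega|\le4$ by Lemma~\ref{lem:views}. By Lemma~\ref{lem:geometry}(3), it vanishes on each component of $\partial\hat V$.

\emph{Its value.} Let $\omega(V)$ be the sum of the values of $\omega$ on lifts of the positively oriented tetrahedra of $V$. The group $G$ acts freely on triangles and tetrahedra, so
\[
\omega(V)=\sum_{i\bmod G}\ \ \sum_{\sigma\subset\hat V/G_i}\omega_i(\sigma).
\]
By \eqref{eq:homeo}, only finitely many tetrahedra $\sigma$ contribute to each inner sum.

We may replace $\pi_i'$ by $\pi_i$ without changing the inner sum. To see this, order the vertices of $V$ and use the prism formula. It writes the change in $\omega_i$ as the coboundary of
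\[
(p_0,p_1,p_2)\mapsto\pm\,\mathbb E\Bigl[\mathbf 1_{i\text{ kept}}\sum_m(-1)^mJ(\pi_ip_0,\dots,\pi_ip_m,\pi'_ip_m,\dots,\pi_i'p_2)\Bigr].
\]
This cochain is $G_i$-invariant, and is supported on triangles where $|\pi_i|<1/4$. There are finitely many such triangles modulo $G_i$, none on the boundary, and each occurs twice with opposite signs.

The piecewise affine interpolation of $\pi_i$ is within $\delta$ of $\pi_i$. By \eqref{eq:homeo} it has degree $\pm1$ over $B(1/8)$. So the inner sum equals the probability that $i$ is kept. Every patch gives at least one orbit of views, and hence
\begin{equation}\label{eq:value}
\omega(V)\ge N/(K+1).
\end{equation}

\emph{Comparison with the simplicial volume.} Realize $W$ as the union of the simplices of the barycentric subdivision of $V$ which miss $\Gamma$. Send the barycentre of each simplex to one of its vertices, chosen in $\Gamma$ whenever possible. This defines a simplicial map $q:W\to V$. It takes the simplicial fundamental chain $z_0$ of $W$ to that of $V$, and it takes the tori around $\Gamma$ into $\Gamma$. It lifts to an equivariant map $\tilde W\to\hat V$. By evaluating on the images of vertices, we regard $\omega$ as a bounded singular cocycle on $W$.

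The stabilizer in $G$ of a line over $\Gamma$ is abelian. Averaging $\omega(gp_*,\cdot,\cdot,\cdot)$ over $g$ with an invariant mean, for a point $p_*$ of the line, gives a bounded, invariant, alternating primitive $\beta$ of $\omega$ on that line. Pull $\beta$ back to the tori around $\Gamma$, and put $\beta=0$ on $\partial V$. Then $\omega(z)-\beta(\partial z)$ has the same value for all relative fundamental cycles $z$ of $W$. For $z=z_0$ this value is $\omega(V)$, because $q$ identifies two vertices of every triangle on the tori around $\Gamma$.

Since $\partial W$ consists of tori, Gromov's equivalence theorem \cite{Gr,BBFIPP} provides fundamental cycles with $\|z\|_1\to\|W,\partial W\|$ and $\|\partial z\|_1\to0$. Therefore $\omega(V)\le4\|W,\partial W\|$, and \eqref{eq:value} completes the proof.
\end{proof}

\subsection{Finding the patches}

Put
\[
m(x,y)=(1-xy)^{-1/2}\begin{pmatrix}1&y\\x&1\end{pmatrix},\qquad\text{so that}\quad m(x,y)a_t=a_t\,m(e^tx,e^{-t}y).
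\]
A \emph{section} is a square $\Sigma=g\,m([-\epsilon,\epsilon]^2)$, and its \emph{box} is $\Sigma a_{[-\epsilon,\epsilon]}$. We take $\epsilon$ so small that a slightly larger box is embedded. On $\Sigma$, the coordinate $x$ is a smooth parameter for the forward endpoint, and $y$ is one for the backward endpoint.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Cover $\Omega$ by finitely many boxes. After enlarging their sections slightly, one of them, $\Sigma$, has the following property. When it is divided into square cells of side $r$, a proportion at least $\alpha'=\alpha'(\Omega,\alpha)>0$ of the cells meet $\Gamma$. We call these cells occupied.

Let $k$ be the number of points of $P\cap[-R,R]^2$. By the K\H ov\'ari--S\'os--Tur\'an theorem \cite{KST}, there is $n$ such that every $n\times n$ array with at least $\alpha'n^2/2$ occupied cells has a fully occupied $2k\times2k$ subarray. Group the cells into $n\times n$ blocks. At least $c\,r^{-2}$ blocks have this many occupied cells.

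In such a block, choose $k$ pairwise non-adjacent columns and $k$ pairwise non-adjacent rows of the subarray. In them we find $k$ points of $\Gamma$ whose horizontal and vertical orders agree with those of $P\cap[-R,R]^2$. Enlarge the block by between $r$ and $2r$ on each side, to a rectangle $Q$ with $\partial Q\cap\Gamma=\emptyset$. Piecewise linear interpolation in each coordinate gives a map $h$ taking our $k$ points to those of $P$. This makes $Q$ a patch, and both coordinates of $h$ are $(2R/r)$-Lipschitz.

Suppose two lifts of such patches are joined by an orbit segment of duration $t$. Their common orbits fill a set of width $O(nre^{-t})$ in the earlier lift and of height $O(nre^{-t})$ in the later one. So the condition for independence holds if $t\ge t_1$, where $t_1$ does not depend on $r$.

The returns to $\Sigma$ in time at most $t_1$ are given by finitely many Lipschitz maps. Hence each patch meets, or is joined within time $t_1$ to, only boundedly many patches. As $r\to0$, the patches returning to themselves within time $t_1$ accumulate on the finitely many points of period at most $t_1$, so there are $o(r^{-2})$ of them. Discard these and choose greedily among the others. We obtain an independent family of at least $c\,r^{-2}$ patches, and Theorem~\ref{thm:patches} applies.
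\end{proof}

\section{Typical closed orbits}

We begin with words, for which the fake horseshoe of \cite{BP} supplies suitable coordinates.

\begin{proof}[Proof of Theorem~\ref{thm:typical}(2)]
The unit vectors crossing the imaginary axis from left to right form a transversal for the modular flow. An orbit is coded by its left and right turns in the Farey tessellation \cite{Se,Gh}. Let $x,y\in(0,1)$ have as binary digits the future letters and the past letters, the latter read backwards. These are monotone continuous parameters for the two endpoints. In them the return map is
\[
(x,y)\mapsto\bigl(2x-e,\ (y+e)/2\bigr),\qquad e=\lfloor2x\rfloor ,
\]
which is the fake horseshoe with its gaps closed up.

Choose $M$ with $n\le4^M<4n$, and put $r=2^{-M}$. The dyadic cells of side $r$ occupied by $\gamma$ correspond to the distinct subwords of length $2M$ of the cyclic word. Let $Z$ be their number. For large $n$, two different positions carry the same subword with probability $4^{-M}$. So the expected sum of the squared multiplicities is at most $2n$, and the Cauchy--Schwarz and Jensen inequalities give $\mathbb EZ\ge n/2$. Changing one letter changes $Z$ by at most $2M$. By McDiarmid's bounded differences inequality, $Z\ge n/4$ with probability tending to $1$.

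In that event, a definite proportion of the cells in a fixed compact subsquare is occupied. The proof of Theorem~\ref{thm:main} now applies, with time counted by returns and $2^{-t}$ in place of $e^{-t}$. It gives $\Vol(\gamma)\ge c\,4^M\geq cn$. The upper bound follows from \eqref{eq:upper}, since $\ell(\gamma)=O(n)$.
\end{proof}

For general $\Lambda$ we use exponential multiple mixing \cite{BEG}. It gives $\sigma>0$ and $l$ such that, for at most four smooth functions supported in a fixed compact set,
\begin{equation}\label{eq:mix}
\Bigl|\int\prod_jf_j(ga_{t_j})\,d\mu-\prod_j\int f_j\,d\mu\Bigr|\ll e^{-\sigma\min_{i\ne j}|t_i-t_j|}\prod_j\|f_j\|_{C^l}.
\end{equation}

\begin{lemma}\label{lem:segments}
There are a section $\Sigma$ and $c>0$ with the following property. Divide $\Sigma$ into cells of side $r=T^{-1/2}$. For $g$ outside a set whose measure tends to $0$ as $T\to\infty$, the segment $ga_{[0,T]}$ meets the box over at least $cT$ different cells.
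\end{lemma}

\begin{proof}
Centre a small section at a non-periodic point, so that its box has no returns at times in $[1,d_0]$, where $d_0$ is a large absolute constant. For each cell $A$ choose a smooth function $0\le f_A\le1$ supported in the box over $A$, with $\int f_A=\nu$ and $\|f_A\|_{C^l}\le T^{O(1)}$. Here $\nu T\le1$ is a fixed positive constant. Put
\[
F=\sum_Af_A\le1,\qquad b=\int F\asymp1,\qquad I_{ij}(g)=\sum_Af_A(ga_i)f_A(ga_j)\le1 .
\]
By Bonferroni's inequality, the number of cells visited is at least
\[
\sum_jF(ga_j)-\sum_{i<j}I_{ij}(g),
\]
where the indices are integers in $[0,T]$. Let $m_1=(\log T)^2$ and $m_2=(\log T)^3$. By \eqref{eq:mix}, the first sum has variance $O(Tm_1)$, so it equals $bT+o(T)$ in probability.

Next, $\int I_{ij}=O(r)$ for every $d=j-i\ge1$. Indeed, we may assume $d\ge d_0$. At time $d$, a lift of the box reaches $O(e^d)$ other lifts. Each transition expands the coordinate $x$ by a factor comparable to $e^d$, so it moves $x$ by at most $r$ only on a set of measure $O(re^{-d})$. The pairs with $j-i\le m_2$ thus contribute $O(Tm_2r)=o(T)$ in mean.

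The sum over $j-i>m_2$ has mean $b\nu T^2/2+o(T)$, by \eqref{eq:mix}. To bound its variance, consider two pairs $(i,j)$ and $(i',j')$.
\begin{itemize}
\item If all four indices are more than $m_1$ apart, the covariance is $O(T^{-10})$.
\item Suppose an index of one pair is within $m_1$ of an index of the other, and each remaining index is more than $m_2$ from the other three. Treat the product of the two close factors as one function, of norm at most $e^{O(m_1)}$. Then \eqref{eq:mix} gives $\int I_{ij}I_{i'j'}=O(\nu^2)$. There are $O(T^3m_1)$ such terms.
\item There are $O(T^2m_2^2)$ other terms, and each is at most $\int I_{ij}=O(\nu)$.
\end{itemize}
The variance is therefore $o(T^2)$. Since $\nu T\le1$, the number of cells visited is at least $bT/2-o(T)$ in probability.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:typical}(1)]
It suffices to consider the closed orbits with length in $[T,T+1]$. Their number is comparable to $e^T/T$, and on average they equidistribute to $\mu$ \cite{Ro}. Given $\eta>0$, there is therefore a compact set $\Omega$ in which all but a proportion $\eta$ of them spend at least half their time.

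On each such orbit $\gamma$ choose $\gg T$ points $g\in\Omega$, at times at least $1$ apart. To each attach the set
\[
\mathcal B(g)=\{g\,m(x,y)a_s:\ |x|\le\epsilon e^{-T},\ |y|,|s|\le\epsilon\},
\]
where $\epsilon=\epsilon(\Omega)$ is small. It has measure $\gg_\Omega e^{-T}$.

These sets have bounded overlap. If $g'\in\mathcal B(g)$, lift both points to $\PSL_2(\R)$. The element of $\Lambda$ representing $\gamma$ moves $g'$ to within bounded distance of $g'a_T$. Given $g'$, there are $O_\Omega(1)$ such elements, and each allows $O(1)$ choices of $g$.

For $g'\in\mathcal B(g)$, the segment $g'a_{[\log T,\,T-\log T]}$ stays within $O(1/T)$ of $\gamma$. Suppose one such $g'$ lies outside the exceptional set of Lemma~\ref{lem:segments}. Then the $O(T^{-1/2})$-neighbourhood of $\gamma$ has measure at least $\alpha$ in the box of $\Sigma$, with constants independent of $\Omega$. Theorem~\ref{thm:main} gives $\Vol(\gamma)\ge cT$, with $c$ independent of $\eta$.

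For the remaining orbits, all the sets $\mathcal B(g)$ lie in a set of measure $o(1)$. Hence there are $o(e^T/T)$ such orbits. Letting $\eta\to0$ and using \eqref{eq:upper} completes the proof.
\end{proof}

\section{The modular surface and its class groups}

Now $\Lambda=\PSL_2(\Z)$. We write $\chi=\chi_D$ and $\ell=\ell(\Gamma_D)$, assume the hypothesis of Theorem~\ref{thm:arith}, and let constants depend on $\kappa$.

We need a version of Linnik's basic lemma, as in \cite{ELMV}, without a loss of $D^\varepsilon$. Sieve bounds have been used for this purpose in related problems \cite{BRS,Kh}. The count of pairs below is of a classical type; compare \cite{GZ}.

To an integral form $(a,b,c)$ of discriminant $D$ associate $S=\left(\begin{smallmatrix}b&2c\\-2a&-b\end{smallmatrix}\right)$, so that $S^2=D$. For two such matrices, $\frac12\operatorname{tr}(SS')=D+2n$ with $n\in\Z$. For $0<|n|<D/2$, let $M(n)$ be the number of $\Lambda$-conjugacy classes of pairs $(S,S')$ with this value of $n$.

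\begin{lemma}\label{lem:pairs}
We have $M(n)\ll_\varepsilon D^\varepsilon$. For $D^{1/4}\le y\le D^{3/4}$,
\[
\sum_{y<|n|\le2y}M(n)\ll y\,L(1,\chi)^2 .
\]
\end{lemma}

\begin{proof}
The matrices $e=(D+S)/2$ and $e'=(D+S')/2$ are integral. Their commutator $ee'-e'e$ anticommutes with $S$, and its square is the scalar $F=n(n+D)\ne0$. So they generate $M_2(\Q)$, and all Hilbert symbols $(D,F)_p$ equal $1$ if $M(n)\ne0$. By the Skolem--Noether theorem, all pairs with the same $n$ are conjugate over $\Q$. Hence $M(n)$ is at most twice the number of homothety classes of lattices in $\Q^2$ preserved by one fixed pair $e,e'$.

This number is $\prod_pM_p$, where $M_p$ counts the vertices of the Bruhat--Tits tree at $p$ preserved by both. As $\Z[e]$ is the maximal order, the vertices preserved by $e$ form a point, an edge or a line, according as $p$ is inert, ramified or split. If two common vertices are at distance $k$, then $e$ and $e'$ are simultaneously triangular modulo $p^k$, and so $p^k\mid F$. Thus $M_p\le v_p(F)+1$ for all $p$, which gives the first assertion. Moreover, $M_p\le1$ for inert $p$, and $M_p\le2$ for ramified $p$.

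The Hilbert symbols give two further conditions. For inert $p$, the valuation $v_p(F)$ is even. For odd $p$ dividing both $D$ and $n$, the integer $F/p^2$ is a square or zero modulo $p$.

For odd $p\mid D$, define $w_p(n)$ to be $1$ if $p\nmid n$, to be $2$ if $p\mid n$ and the last condition holds, and to be $0$ otherwise. This function has period $p^2$. The polynomial $k(k+D/p)$ is a square or zero for exactly $(p+1)/2$ residues $k$, so $w_p$ has mean $1+p^{-2}$.

Let $q=16\prod p^2$ and $w=\prod w_p$, both products being over the odd primes $p\mid D$ with $p\le(\log D)/200$. Then $q\le D^{1/50}$ for large $D$, and $w$ has period $q$ and bounded mean. Define a multiplicative function $f$ by $f(2^k)=k+1$ and, for odd $p$ and $k\ge1$,
\[
f(p^k)=\begin{cases}1&p\mid q,\\ 2&p\mid D,\ p\nmid q,\\ 1+\chi(p)+\dots+\chi(p)^k&p\nmid D.\end{cases}
\]
We have shown that $M(n)\le2\,w(n)f(|n|)f(n+D)$.

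We use the following case of Henriot's uniform Nair--Tenenbaum bound \cite[Theorem 5]{He}, with its right side bounded by an Euler product. Let $l_1,l_2$ be non-proportional primitive linear polynomials, with integer coefficients at most $x^{10}$ in absolute value, whose product has no fixed prime divisor and no zero in $(x,2x]$. Let $\rho(p)$ count the roots of $l_1l_2$ modulo $p$, and let $\mathcal P$ be the set of primes modulo which $l_1$ and $l_2$ have a common root. Then, for multiplicative $f$ with $0\le f(p^k)\le k+1$,
\[
\sum_{x<k\le2x}f(|l_1(k)|)f(|l_2(k)|)\ll x\exp\Bigl(\sum_{p\le x}\frac{\rho(p)(f(p)-1)}p+O\Bigl(\sum_{p\in\mathcal P}\frac1p\Bigr)\Bigr).
\]

Write $n=\pm(qk+a)$ with $0\le a<q$, so that $k\asymp y/q\ge D^{1/5}$. Let $l_1,l_2$ be $qk+a$ and $qk+a\pm D$ divided by their contents. The contents divide $q$, so this changes the values of $f$ by a bounded factor. For $p\mid q$ we have $v_p(D)<v_p(q)$, so one of $l_1,l_2$ is a nonzero constant modulo $p$. Thus there is no fixed prime divisor, and $\mathcal P$ consists of the prime divisors of $D$ greater than $(\log D)/200$. There are $O(\log D)$ of these, so their reciprocals have bounded sum. For $p\nmid qD$ we have $\rho(p)=2$. Summing over $a$ with the weight $w$ gives
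\[
\sum_{y<|n|\le2y}M(n)\ll y\exp\Bigl(2\sum_{p\le D}\frac{\chi(p)}p\Bigr)\asymp y\,L\Bigl(1+\frac1{\log D},\chi\Bigr)^2 .
\]
The hypothesis on zeros gives $L'/L\ll\log D$ on $[1,1+1/\log D]$ \cite[Theorem 11.4]{MV}. So the last $L$-value is comparable to $L(1,\chi)$.
\end{proof}

We can now compare the volume of $\Gamma_D$ with its length.

\begin{proof}[Proof of Theorem~\ref{thm:arith}]
Put $r=\ell^{-1/2}$. For each $S$ choose $g_S\in\PSL_2(\R)$ with $g_S^{-1}Sg_S=\sqrt D\,\mathrm{diag}(1,-1)$. The lines $g_Sa_\R$ are the lifts of the components of $\Gamma_D$. Consider the tubes
\[
U_S=\{g_Sa_t\,m(x,y):t\in\R,\ |x|,|y|\le r\},
\]
and let $N(g)$ be the number of tubes containing $g$. This is a function on $X$, supported within $O(r)$ of $\Gamma_D$, and $\int N\,d\mu\asymp r^2\ell=1$.

Suppose that $g\in U_S\cap U_{S'}$ with $S\ne S'$. Both $g^{-1}Sg/\sqrt D$ and $g^{-1}S'g/\sqrt D$ differ from $\mathrm{diag}(1,-1)$ by $O(r)$ off the diagonal and by $O(r^2)$ on it. Hence $|n|\le Y$, where $Y\asymp r^2D=D^{1/2+o(1)}$. Write
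\[
\frac{(g_Sa_t)^{-1}S'g_Sa_t}{\sqrt D}=\begin{pmatrix}z&e^{-t}u\\e^tv&-z\end{pmatrix},\qquad z=1+\frac{2n}D,\quad uv=1-z^2 .
\]
If $n=0$, then $z=1$ and $uv=0$, so the rational matrix $S-S'$ kills an eigenvector of $S$. It also kills the Galois conjugate eigenvector, which contradicts $S\ne S'$. So $n\neq0$ and $|uv|\asymp|n|/D$. The off-diagonal entries are then both $O(r)$ only for $t$ in an interval of length $O(1+\log(Y/|n|))$. Therefore $U_S\cap U_{S'}$ has measure $O\bigl(r^2(1+\log(Y/|n|))\bigr)$.

Unfolding, and applying Lemma~\ref{lem:pairs} on dyadic ranges, we obtain
\begin{align*}
\int N(N-1)\,d\mu&\ll r^2\sum_{0<|n|\le Y}M(n)\Bigl(1+\log\frac Y{|n|}\Bigr)\\
&\ll r^2\bigl(D^{1/4+\varepsilon}+Y\,L(1,\chi)^2\bigr)\ll1 .
\end{align*}
By the Cauchy--Schwarz inequality, the support of $N$ has measure at least some $2\alpha>0$ independent of $D$. Choose a compact set $\Omega$ with $\mu(X\setminus\Omega)\le\alpha$. Theorem~\ref{thm:main} gives $\Vol(\Gamma_D)\ge c\,r^{-2}=c\,\ell$, and \eqref{eq:upper} gives the upper bound.
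\end{proof}

\begin{thebibliography}{99}

\bibitem{Be} J. Behrstock. Asymptotic geometry of the mapping class group and Teichm\"uller space. \emph{Geom. Topol.} 10, 2006.

\bibitem{BPS} M. Bergeron, T. Pinsky and L. Silberman. An upper bound for the volumes of complements of periodic geodesics. \emph{Int. Math. Res. Not.}, 2019.

\bibitem{BBFS} M. Bestvina, K. Bromberg, K. Fujiwara and A. Sisto. Acylindrical actions on projection complexes. \emph{Enseign. Math.} 65, 2019.

\bibitem{BEG} M. Bj\"orklund, M. Einsiedler and A. Gorodnik. Quantitative multiple mixing. \emph{J. Eur. Math. Soc.} 22, 2020.

\bibitem{BP} C. Bonatti and T. Pinsky. Lorenz attractors and the modular surface. arXiv:2001.05733.

\bibitem{BRS} J. Bourgain, Z. Rudnick and P. Sarnak. Spatial statistics for lattice points on the sphere I: individual results. \emph{Bull. Iranian Math. Soc.} 43, 2017.

\bibitem{BrPS} A. Brandts, T. Pinsky and L. Silberman. Volumes of hyperbolic three-manifolds associated with modular links. \emph{Symmetry} 11, 2019.

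\bibitem{BBFIPP} M. Bucher, M. Burger, R. Frigerio, A. Iozzi, C. Pagliantini and M. B. Pozzetti. Isometric embeddings in bounded cohomology. \emph{J. Topol. Anal.} 6, 2014.

\bibitem{CT} J. Cannon and W. Thurston. Group invariant Peano curves. \emph{Geom. Topol.} 11, 2007.

\bibitem{CKMV} T. Cremaschi, Y. Krifka, D. Mart\'inez-Granado and F. Vargas Pallete. Volume bound for the canonical lift complement of a random geodesic. \emph{Trans. Amer. Math. Soc. Ser. B} 10, 2023.

\bibitem{dPHR} T. de Paiva, C. O. Y. Hui and J. A. Rodr\'iguez Migueles. The Lorenz braid index and hyperbolic volume. arXiv:2609.14931.

\bibitem{ELMV} M. Einsiedler, E. Lindenstrauss, P. Michel and A. Venkatesh. The distribution of closed geodesics on the modular surface, and Duke's theorem. \emph{Enseign. Math.} 58, 2012.

\bibitem{FH} P. Foulon and B. Hasselblatt. Contact Anosov flows on hyperbolic 3-manifolds. \emph{Geom. Topol.} 17, 2013.

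\bibitem{FPS} R. Frigerio, M. B. Pozzetti and A. Sisto. Extending higher-dimensional quasi-cocycles. \emph{J. Topol.} 8, 2015.

\bibitem{Gh} \'E. Ghys. Knots and dynamics. In \emph{International Congress of Mathematicians, Vol. I}. Eur. Math. Soc., 2007.

\bibitem{Gr} M. Gromov. Volume and bounded cohomology. \emph{Publ. Math. IH\'ES} 56, 1982.

\bibitem{GZ} B. Gross and D. Zagier. On singular moduli. \emph{J. Reine Angew. Math.} 355, 1985.

\bibitem{He} K. Henriot. Nair--Tenenbaum bounds uniform with respect to the discriminant. \emph{Math. Proc. Cambridge Philos. Soc.} 152, 2012. Erratum, 157, 2014.

\bibitem{Kh} I. Khayutin. Joint equidistribution of CM points. \emph{Ann. of Math.} 189, 2019.

\bibitem{KST} T. K\H ov\'ari, V. T. S\'os and P. Tur\'an. On a problem of K. Zarankiewicz. \emph{Colloq. Math.} 3, 1954.

\bibitem{MV} H. Montgomery and R. Vaughan. \emph{Multiplicative number theory I: classical theory}. Cambridge University Press, 2007.

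\bibitem{Ro} T. Roblin. Ergodicit\'e et \'equidistribution en courbure n\'egative. \emph{M\'em. Soc. Math. Fr.} 95, 2003.

\bibitem{RM} J. A. Rodr\'iguez-Migueles. A lower bound for the volumes of complements of periodic geodesics. \emph{J. Lond. Math. Soc.} 102, 2020.

\bibitem{Se} C. Series. The modular surface and continued fractions. \emph{J. London Math. Soc.} 31, 1985.

\bibitem{Th} W. Thurston. Hyperbolic structures on 3-manifolds, II: surface groups and 3-manifolds which fiber over the circle. arXiv:math/9801045.

\end{thebibliography}
\end{document}
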